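# The Overhauser instability of the electron gas: sharp bounds on the energy gain and the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the electron gas in two and three dimensions at high density in unrestricted Hartree–Fock theory. Overhauser showed that the Fermi gas is not the ground state. We determine, up to constant factors, the energy gained by symmetry breaking and the temperature at which the symmetry is restored. In atomic units, with $\delta=\exp(-\pi^{3/2}\sqrt{k_F})$, they are $k_F^2\delta^2$ per particle and $k_F^2\delta$. A state that realizes a fixed fraction of the gain must contain exponentially many density waves. We also determine how much screening makes the Fermi gas the exact ground state. The lower bounds rest on estimates for the entropy relative to an infinitely extended reference state.

## 1 Introduction, set-up and main results

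### 1.1 Introduction

The homogeneous electron gas has been the basic model of a metal since the work of Bloch and Wigner around 1930. For thirty years it was natural to believe that, at high density, its Hartree–Fock ground state is the filled Fermi ball. In 1960–62 Overhauser [1] found that this is false. Because of the long range of the Coulomb force, a spin density wave with wave number $2k_F$ lowers the energy at every density. This raised three questions: how much energy is gained, up to which temperature does the instability survive, and how many waves does a state of low energy contain?

Numerical studies have found several phases with broken translation symmetry [2, 3], but at high density the gain is too small to be resolved. Trial states were analyzed by Bernu, Delyon, Duneau and Holzmann in two dimensions [4] and by Delyon, Bernu, Baguet and Holzmann in three [5]. The spin density wave of [5] gains an energy with exponential factor $\exp(-23.14/\sqrt{r_s})$, where $r_s$ is the Wigner–Seitz radius. A closely related instability has been studied in dense quark matter. In that literature one finds the role of the curvature of the Fermi surface [6, 7] and the proposal to cover this surface by many patches, each with its own wave [8].

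Lower bounds have to hold for all states. The best ones known to us are due to Gontier, Hainzl and Lewin [9]. They proved that the gain and the critical temperature are exponentially small in $r_s^{-1/2}$, with an exponent that does not match the trial states. Translation-invariant states are treated in [10].

In this paper we close the gap. Our upper and lower bounds differ only by constant factors. In three dimensions the gain per particle is of order $r_s^{-2}\exp(-15.42\ldots/\sqrt{r_s})$, which is exponentially larger than the gain of any bounded number of waves.

We follow the strategy that Deuchert [11] used for the BCS functional in infinite volume. The free energy is measured from a reference state, chosen so that the one-body terms become part of a relative entropy. An inequality from [12, 13] bounds this entropy by a quadratic form, which is compared with the interaction by means of a two-body operator. What the quadratic form misses is recovered from the non-quadratic part of the entropy. The quadratic form is also the basis of [9], where it is compared with the interaction at all center-of-mass momenta at once. We use it alone only at large center-of-mass momenta, together with a sharp anisotropic Kato inequality. At small momenta we prove a new bound on the exchange energy that uses the full relative entropy.

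### 1.2 Set-up

#### 1.2.1 Periodic states and the Hartree–Fock functional

Let $d\in\{2,3\}$. Starting from Hartree atomic units, we measure lengths in units of $k_F^{-1}$, and energies and temperatures in units of $k_F^2$. The Fermi momentum is then $1$ and the coupling constant is $g=1/k_F$. The interaction is
$$V(z)=\frac{e^{-\kappa|z|}}{|z|}=\int_{\mathbb R^d}v(t)e^{it\cdot z}\,dt,\qquad v(t)=c_d(t^2+\kappa^2)^{\frac{1-d}2},$$
with $c_2=1/(2\pi)$, $c_3=1/(2\pi^2)$ and $\kappa\ge0$. The Coulomb case is $\kappa=0$.

We work with operators on $L^2(\mathbb R^d;\mathbb C^2)$ that commute with the translations of some lattice $\mathcal L$, as in [14]. The symbol $\operatorname{Tr}$ denotes the trace per unit volume, and $\|\cdot\|_1,\|\cdot\|_2$ are the associated Schatten norms. Functions of the momentum $k$ are identified with Fourier multipliers. If $\|B\|_2<\infty$, we expand the kernel over the reciprocal lattice:
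$$B(x,y)=\sum_{s\in\mathcal L^*}e^{is\cdot(x+y)/2}B_s(x-y),\qquad B_s(z)=\int\hat B_s(k)e^{ik\cdot z}\frac{dk}{(2\pi)^d}.$$
Then $\|B\|_2^2=\sum_s\|B_s\|_{L^2}^2$. The $2\times2$ matrix $\hat B_s(k)$ is the matrix element of a Bloch fiber of $B$ between the momenta $k-s/2$ and $k+s/2$. In particular, its norm is at most $\|B\|$. The exchange form is
$$X(B,B')=\sum_s\langle B_s,VB'_s\rangle_{L^2},\qquad X(B)=X(B,B).$$

Let $\gamma_0=\mathbb 1(|k|\le1)$ be the paramagnetic Fermi gas. A *state* is an operator $0\le\gamma\le1$, periodic with respect to some lattice, with $\operatorname{Tr}k^2\gamma<\infty$ and $\operatorname{Tr}\gamma=\operatorname{Tr}\gamma_0$. Its energy and free energy per unit volume are
$$\mathcal E(\gamma)=\tfrac12\operatorname{Tr}k^2\gamma+\tfrac g2J(\gamma)-\tfrac g2X(\gamma),\qquad \mathcal F_T(\gamma)=\mathcal E(\gamma)-TS(\gamma).$$
Here $S(\gamma)=-\operatorname{Tr}\varphi(\gamma)$ with $\varphi(x)=x\ln x+(1-x)\ln(1-x)$. The direct energy in the neutralizing background is
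$$J(\gamma)=(2\pi)^d\sum_{s\neq0}v(s)|\rho_s|^2\ge0,$$
where $\rho_s$ are the Fourier coefficients of the density. The exchange term is finite by Kato's inequality $|z|^{-1}\le C|k|$. We define
$$f(T)=\inf_\gamma\mathcal F_T(\gamma),$$
where the infimum runs over all lattices and all states.

#### 1.2.2 The free energy relative to a fluid state

For a periodic operator $0\le\gamma\le1$ with $\operatorname{Tr}(1+k^2)\gamma<\infty$, let $m$ be the positive measure on $[0,1]\times\mathbb R^d$ given by
$$m(I\times U)=\operatorname{Tr}\big[\mathbb 1_I(\gamma)\mathbb 1_U(k)\big].$$
Let $n=(1+e^{\tilde\epsilon(k)/T})^{-1}$, where $T>0$ and $\tilde\epsilon-k^2/2$ is bounded. The relative entropy per unit volume is
$$\mathcal H(\gamma,n)=\int h(x,n(k))\,dm,\qquad h(x,y)=x\ln\frac xy+(1-x)\ln\frac{1-x}{1-y}.$$
Since $h(x,y)=\varphi(x)-\varphi(y)-\varphi'(y)(x-y)\ge0$, the entropy $S(\gamma)$ is finite and
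$$T\mathcal H(\gamma,n)=\operatorname{Tr}\tilde\epsilon(\gamma-n)-TS(\gamma)+TS(n).\tag{1.1}$$
For $\kappa=0$, Lemma 7 in the appendix provides a state $n_T$ of this form with $\tilde\epsilon=k^2/2-g\,v*n_T-\mu$. Expanding the exchange term around it gives, for every state $\gamma$,
$$\mathcal F_T(\gamma)-\mathcal F_T(n_T)=T\mathcal H(\gamma,n_T)-\tfrac g2X(\gamma-n_T)+\tfrac g2J(\gamma).\tag{1.2}$$

At zero temperature we put $\epsilon(k)=(k^2-1)/2$, $\Sigma=v*\gamma_0$ and $Q=\gamma-\gamma_0$. Then
$$\mathcal E(\gamma)-\mathcal E(\gamma_0)=\operatorname{Tr}(\epsilon-g\Sigma)Q-\tfrac g2X(Q)+\tfrac g2J(\gamma).\tag{1.3}$$
The function $\Sigma$ is radial and non-increasing, and $\operatorname{Tr}Q=0$. Moreover, $\hat Q_0(k)$ has the sign of $\epsilon(k)$. Hence $\operatorname{Tr}\Sigma Q\le0$, and
$$\mathcal E(\gamma)-\mathcal E(\gamma_0)\ge\mathcal T-\tfrac g2X(Q),\qquad \mathcal T:=\operatorname{Tr}\epsilon Q=\int|\epsilon(k)|\,|x-\gamma_0(k)|\,dm.\tag{1.4}$$

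### 1.3 Main results

The small parameter of the problem is
$$\delta=\exp\big(-\pi^{3/2}g^{-1/2}\big).$$
Thus $\delta=\exp(-b_d/\sqrt{r_s})$, with $b_3=\pi^{3/2}(9\pi/4)^{1/6}\approx7.714$ and $b_2=\pi^{3/2}2^{1/4}\approx6.622$. In the three theorems, $g_0,c,C$ are positive constants that depend only on $d$, and $0<g\le g_0$.

**Theorem 1.** *Let $\kappa=0$.*

*(a) The ground state energy satisfies*
$$c\,\delta^2\le\mathcal E(\gamma_0)-f(0)\le C\delta^2.$$

*(b) If $T\ge C\delta$, then $\mathcal F_T$ has a unique minimizer. It is translation-invariant and paramagnetic.*

*(c) If $0\le T\le c\,\delta$, then every translation-invariant state $\gamma$ satisfies $\mathcal F_T(\gamma)\ge f(T)+c\,\delta^2$.*

By a *wave* of a state $\gamma$ we mean a pair $\{s,-s\}$ with $\gamma_s\ne0$ and $\big||s|-2\big|\le\sqrt\delta$. Let $e_M$ be the infimum of $\mathcal E$ over states with at most $M$ waves. All other Fourier components are unrestricted.

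**Theorem 2.** *Let $\kappa=0$. For every integer $M\ge1$,*
$$c\min\big\{M\delta^{\frac{d+3}2},\delta^2\big\}\le\mathcal E(\gamma_0)-e_M\le C\min\big\{M\delta^{\frac{d+3}2},\delta^2\big\}.$$

**Theorem 3.** *If $\kappa\ge C\delta^{\frac12+\frac1\pi}$, then $\gamma_0$ is the unique minimizer of $\mathcal E$. If $\kappa\le c\,\delta^{\frac12+\frac1\pi}$, then $\gamma_0$ is not a minimizer.*

**Remark 1.** For $d=3$ and $M=1$, Theorem 2 shows that the exponent found in [5] is optimal for a single wave. A state that realizes half of the true gain needs at least $c\,\delta^{(1-d)/2}$ waves. If $\mathcal L$ has a basis of vectors of length at most $R$, then $\mathcal L^*$ has at most $(1+R)^d$ points with $|s|\le3$. Such a state therefore has $R\ge c\,\delta^{(1-d)/(2d)}$. In particular, at high density no crystal whose periods are bounded by a power of $1/r_s$ is a Hartree–Fock ground state.

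**Remark 2.** A density matrix on a torus of side $L$ becomes a periodic operator on $\mathbb R^d$ when its kernel is multiplied by the Brillouin-zone average of $e^{i\theta\cdot(x-y)}$. This preserves the density and the entropy per volume, and changes the energy per volume by $O(1/L)$. Our lower bounds thus also apply to the thermodynamic limit on tori.

**Remark 3.** We do not determine the constant prefactors, and we do not claim that $f(0)$ is attained by a periodic state. The ideas behind our trial states come from [1, 5, 7, 8]. The main new results are the matching lower bounds.

## 2 Proof of Theorems 1–3

The proof has four steps. We write $X=X_>+X_<$, where $X_>$ contains the terms with $|s|\ge1$ and $X_<$ those with $|s|<1$. In Step 1 we dominate $X_>$ by the quadratic lower bound for the relative entropy. This is where $\delta$ arises. In Step 2 we show that $X_<$ costs only a fraction of order $\sqrt g$ of the relative entropy. Step 3 combines these estimates, and Step 4 contains the trial states.

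Constants $c,C$ depend only on $d$, and $g$ is small. We use
$$\ell_0=\tfrac12\ln\frac1\delta,\qquad\text{so that}\qquad \frac g2=\frac{\pi^3}{8\ell_0^2}.\tag{2.1}$$
For $\ell>0$ and $0\le\sigma\le\infty$, let $\lambda(\ell,\sigma)$ be the norm of the integral operator with kernel $\min\{t,t',\sigma\}$ on $L^2(0,\ell)$. It is computed in Lemma 8.

We will often use the Schur test. If $u\ge0$ is even, $w\ge0$, and $\psi$ vanishes where $w$ does, then
$$\iint u(k-k')|\psi(k)||\psi(k')|\,dk\,dk'\le\int\frac{u*w}{w}\,|\psi|^2.\tag{2.2}$$
The constraint $\operatorname{Tr}\gamma=\operatorname{Tr}\gamma_0$ is not used in Steps 1 and 2.

### 2.1 Step 1: The relative entropy and the exchange term at large wave vectors

We begin with the entropy inequality of [11, 12, 13], written for the trace per unit volume.

**Lemma 1.** *Let $n=(1+e^{\tilde\epsilon/T})^{-1}$, $Q=\gamma-n$ and $K=\tilde\epsilon/\tanh(\tilde\epsilon/2T)$. Then $K\ge\max\{|\tilde\epsilon|,2T\}$ and*
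$$T\mathcal H(\gamma,n)\ge\sum_s\langle Q_s,K_sQ_s\rangle,\qquad K_s(k)=\tfrac12\big(K(k+\tfrac s2)+K(k-\tfrac s2)\big).$$

*Proof.* By the scalar inequality in [13, Lemma 1],
$$h(x,y)\ge\frac{\ln((1-y)/y)}{1-2y}(x-y)^2$$
for $0\le x\le1$ and $0<y<1$. Integration against $m$ gives
$$T\mathcal H\ge\int K(k)(x-n(k))^2\,dm=\|QK^{1/2}\|_2^2=\|K^{1/2}Q\|_2^2.$$
We average the last two expressions. ∎

Fix $s\ne0$ and write $k=(p,q)\in\mathbb R\times\mathbb R^{d-1}$, with $p$ the component along $s$. Put $\nu=1-s^2/4$ and
$$D_s(k)=\tfrac12\big(|\epsilon(k+\tfrac s2)|+|\epsilon(k-\tfrac s2)|\big)=\tfrac12\max\big\{|s||p|,\,|p^2+q^2-\nu|\big\},$$
$$\varrho_s(q)=\big||q|-\sqrt{\nu_+}\big|.$$
Let $|s|\ge1$. Then $|p|\le2D_s$ and $\nu\le3/4$. Treating $|p|\le1$ and $|p|\ge1$ separately, we find $p^2\le8D_s$. Consequently
$$10D_s\ge|q^2-\nu|\ge\max\big\{\varrho_s^2,\ \sqrt{|\nu|}\,\varrho_s\big\}.\tag{2.3}$$
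This is how the curvature of the Fermi surface enters. The next lemma turns it into an operator inequality.

**Lemma 2.** *Let $q_0\ge0$ and $\varrho(q)=\big||q|-q_0\big|$. The following inequalities hold as quadratic forms on $L^2(\mathbb R^d)$, with $C$ independent of $q_0$.*

*(a) For $\kappa\ge0$ and $0<\eta\le1$,*
$$V\le\frac8{\pi^3}\Big(\ln\frac1\eta+C\Big)^2\max\{|p|,\eta\varrho(q)\}.$$

*(b) For $0<\kappa\le1$,*
$$V\le\frac8{\pi^3}\Big(\frac{\ln(1/\kappa)+C}{1+2/\pi}\Big)^2\max\{|p|,\varrho(q)^2/10\}.$$

*Proof.* We first remove the transverse variables. Write $z=(z_\parallel,z_\perp)$ and
$$V(z)=\frac2{\sqrt\pi}\int_0^\infty e^{-\kappa^2/4r^2}e^{-r^2z_\parallel^2}e^{-r^2z_\perp^2}\,dr.\tag{2.4}$$
In the variable $q$, the last factor acts by convolution with the probability density $G_r(q)=(4\pi r^2)^{(1-d)/2}e^{-q^2/4r^2}$.

Every translate of $G_r$ gives mass at most $Cb/r$ to the set $\{\varrho\le b\}$. Hence
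$$G_r*\varrho^{-1/2}\le Cr^{-1/2}.$$
If $r\le\varrho(q)$ we can do better. For $|q'|\le\varrho(q)/2$ we use
$$\varrho(q-q')^{-1/2}\le\varrho(q)^{-1/2}\big(1+C|q'|/\varrho(q)\big).$$
For larger $|q'|$ we use $G_r(q')\le Ce^{-c\varrho(q)^2/r^2}G_{2r}(q')$ and the previous bound. Together with (2.2), this gives
$$e^{-r^2z_\perp^2}\le\phi\big(r/\varrho(q)\big),\qquad\phi(r)=\begin{cases}1+Cr,&r\le1,\\ Cr^{-1/2},&r>1.\end{cases}$$

We insert this in (2.4). The resulting operator is diagonal in $q$. For fixed $q$ it is the convolution in $p$ with
$$\frac1\pi\int_0^\infty e^{-R^2/4r^2}\phi(r)\frac{dr}r\le\frac1\pi\ln_+\frac1R+C\min\{1,R^{-1/2}\},\qquad R=\frac{\sqrt{(p-p')^2+\kappa^2}}{\varrho}.\tag{2.5}$$

Let $N$ be the smallest constant for which this convolution is bounded by $N\max\{|p|,\eta\varrho\}$. We rescale $p$ by $\varrho$ and set
$$\tilde\kappa=\kappa/\varrho,\qquad\omega(p)=\max\{|p|,\eta\},\qquad\ell=\ln(1/\eta),\qquad\sigma=\ln_+(1/\tilde\kappa).$$
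Then $N$ is the norm of the kernel (2.5) on $L^2(dp/\omega)$. With $\omega'=\omega(p')$, we have
$$\ln_+\frac1R\le\ln_+\frac1{\max\{\omega,\omega',\tilde\kappa\}}+\ln_+\frac{\max\{\omega,\omega'\}}{|p-p'|}.\tag{2.6}$$
There are three kernels to estimate.

The first term in (2.6) is supported in $[-1,1]^2$. The map $t(p)=\int_{|p|}^1dp'/\omega(p')$ identifies $([-1,1],dp/\omega)$ with two copies of $([0,\ell+1],dt)$, and $\ln(1/\omega(p))\le t(p)$. This kernel is therefore at most $\min\{t,t',\sigma\}$, and its norm is at most $2\lambda(\ell+1,\sigma)$.

The second term in (2.6) is at most $2\omega/\omega'$ if $\omega'\ge2\omega$, and at most $2\omega'/\omega$ if $\omega'\le\omega/2$. Otherwise it is at most $\ln_+(2\omega/|p-p'|)$. Its integral against $dp'/\omega'$ is thus bounded uniformly in $p$ and $\eta$, and so is its norm.

Finally, splitting at $|p'|=1$ gives
$$\sup_p\int\min\{1,R^{-1/2}\}\frac{dp'}{\omega'}\le2(\ell+1)\min\{1,\tilde\kappa^{-1/2}\}+C.$$
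Altogether,
$$N\le\frac2\pi\lambda(\ell+1,\sigma)+C(\ell+1)\min\{1,\tilde\kappa^{-1/2}\}+C.\tag{2.7}$$

Part (a) follows from $\lambda(\ell+1,\sigma)\le4(\ell+1)^2/\pi^2$. For (b) we choose, for each $q$, $\eta=\min\{1,\varrho/10\}$, and put $L=1+\ln(10/\kappa)$.

- If $\kappa\le\varrho\le10$, then $\ell+1+\sigma=L$. Lemma 8 gives $N\le\frac2\pi L^2/(1+\pi/2)^2+CL$.
- If $\varrho<\kappa$, then $\sigma=0$ and $(\ell+1)\tilde\kappa^{-1/2}=(L+\ln\tilde\kappa)\tilde\kappa^{-1/2}$. Hence $N\le CL$.
- If $\varrho>10$, then $\ell=0$ and $N\le C$.

This proves (b). ∎

**Lemma 3.** *For every $A\ge1$ there is $C_A\ge1$ such that the following holds for all sufficiently small $g$ and all $|s|\ge1$. With $\tau=C_A\delta$,*
$$\tfrac g2V\le\Big(1-\frac A{\ell_0}\Big)\max\{D_s,\sqrt\tau\,\varrho_s\}.\tag{2.8}$$
*If $\kappa\ge C_A\delta^{\frac12+\frac1\pi}$, then*
$$\tfrac g2V\le\Big(1-\frac A{\ell_0}\Big)D_s.\tag{2.9}$$

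*Proof.* Suppose first that $|s|/2\le1-1/\ell_0$. Then $\nu\ge1/\ell_0$, and (2.3) gives $D_s\ge c\max\{|p|,\ell_0^{-1/2}\varrho_s\}$. By Lemma 2(a) and (2.1),
$$\tfrac g2V\le C\Big(\frac{\ln\ell_0}{\ell_0}\Big)^2D_s,$$
which implies both claims.

Otherwise $D_s\ge(1-1/\ell_0)|p|$. Lemma 2(a) with $\eta=\sqrt\tau$ gives (2.8) with the prefactor
$$\Big(1-\frac1{\ell_0}\Big)^{-1}\Big(1-\frac{\frac12\ln C_A-C}{\ell_0}\Big)^2.$$
This is at most $1-A/\ell_0$ if $C_A$ is large and $g$ is small.

For (2.9) it suffices to take $\kappa=C_A\delta^{1/2+1/\pi}$, because $V$ decreases with $\kappa$. Then $\ln(1/\kappa)=(1+2/\pi)\ell_0-\ln C_A$. We conclude in the same way from Lemma 2(b) and (2.3). ∎

### 2.2 Step 2: The exchange term at small wave vectors

For $s=0$ the function $K_s$ is small on the whole Fermi surface, and curvature gives no help. Here Lemma 1 is wasteful. A small occupation number $x$ outside the Fermi sea costs an energy linear in $x$, while Lemma 1 only charges $x^2$. We now recover the linear cost. The separate treatment of particle–hole and particle–particle blocks is borrowed from the proof of the Lieb–Thirring inequality at positive density [15].

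Let $0<T\le1$, and put
$$\Lambda=\ln\Big(2+\frac1{\max\{T,\kappa\}}\Big),\qquad\Pi_E=\mathbb 1(|\epsilon|\le E).$$

**Lemma 4.** *(a) Suppose that $0\le w\le1/T$, and that the integral of $w$ over every ball of radius $r$ is at most $C\min\{r,1\}^{d-1}$. Then $v*w\le C\Lambda$. Moreover, $v*\Pi_E\le C\Lambda E$ for $E\ge T$.*

*(b) If $B=B\Pi_E$ is bounded and $E\ge T$, then $X(B)\le C\Lambda E\|B\|_2^2$.*

*(c) If in addition $B'=\Pi_{E'}B'\Pi_{E''}$ with $\|B'\|\le1$ and $E',E''\ge T$, then*
$$|X(B,B')|\le C\Lambda\sqrt{E'E''}\,\|B\|_1.$$

*Proof.* (a) Decompose the convolution into dyadic annuli. The annulus of radius $r$ contributes at most
$$C\min\{1,\ r/T,\ (r/\kappa)^{d-1},\ r^{1-d}\},$$
and the sum is at most $C\Lambda$. For $E\le1$ we apply this to $w=\Pi_E/E$. For $E\ge1$ the support of $\Pi_E$ lies in a ball of radius $C\sqrt E$, so $v*\Pi_E\le C\sqrt E$.

(b) Apply (2.2) to each $\hat B_s$, with $w(k)=\Pi_E(k-s/2)$.

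(c) With $U_t=e^{it\cdot x}$, we have
$$X(B,B')=\int v(t)\operatorname{Tr}\big[B^*U_tB'U_t^*\big]\,dt.$$
The sums and integrals converge absolutely by the estimate used for (b). The polar decomposition of $B$ bounds the modulus of the trace by
$$\big(\operatorname{Tr}|B^*|U_t\Pi_{E'}U_t^*\big)^{1/2}\big(\operatorname{Tr}|B|U_t\Pi_{E''}U_t^*\big)^{1/2}.$$
Now use the Cauchy–Schwarz inequality in $t$, the identity $\int v(t)U_t\Pi_EU_t^*\,dt=v*\Pi_E$, and (a). ∎

**Lemma 5.** *Let $n=(1+e^{\tilde\epsilon/T})^{-1}$ with $\tilde\epsilon/\epsilon\ge1$. Then*
$$X_<(\gamma-n)\le C\Lambda\,T\mathcal H(\gamma,n).$$

*Proof.* Write $Q=\gamma-n$ and $\mathcal H=\mathcal H(\gamma,n)$. With $P_0=\mathbb 1(|\epsilon|<8T)$ and $P_\pm=\mathbb 1(\pm\epsilon\ge8T)$,
$$Q=QP_0+P_0Q(1-P_0)+P_+QP_-+P_-QP_++P_+QP_++P_-QP_-.$$
Both $\sqrt X$ and $\sqrt{X_<}$ are seminorms invariant under taking adjoints, so we can treat the terms separately. The first two are controlled by Lemma 4(b) and the bound $2\|Q\|_2^2\le\mathcal H$ from Lemma 1.

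*The particle–hole blocks.* For $|s|<1$, the $s$-component of $P_+QP_-$ is supported in
$$\Omega_s=\{|k-\tfrac s2|<1<|k+\tfrac s2|\}=\{|k^2-\nu|<k\cdot s\}.$$
This set lies in $\{\frac12\le|k|\le\frac32\}$. It meets the ray in a unit direction $e$ in an interval of length $(e\cdot s)_+$. The function $w=\mathbb 1_{\Omega_s}/(k\cdot s+T)$ thus has a uniformly bounded integral along every ray, and it satisfies the hypotheses of Lemma 4(a).

On $\Omega_s$ we have $k\cdot s+T\le CK_s$. By (2.2) and Lemma 1,
$$X_<(P_+QP_-)\le C\Lambda\sum_s\langle Q_s,K_sQ_s\rangle\le C\Lambda T\mathcal H.$$

*The particle–particle block.* For $j\ge1$, let
$$P_j=\mathbb 1(2^{j+2}T\le\epsilon<2^{j+3}T),\qquad\Gamma_j=\gamma\,\mathbb 1(\gamma>4^{-j}).$$
We write $P_{>j},P_{\ge j},P_{\le j}$ for the corresponding sums over indices $i\ge1$. Let $\mathcal H_j$ be the part of the integral defining $\mathcal H$ in which $k$ lies in the support of $P_j$. Then $\sum_j\mathcal H_j\le\mathcal H$.

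On the support of $P_j$ we have $y:=n(k)\le e^{-2^{j+2}}\le4^{-j}$. We need two scalar estimates.

- If $x\le4^{-j}$, then $\partial_x^2h\ge4^j$ between $x$ and $y$. Hence $(x-y)^2\le2\cdot4^{-j}h(x,y)$.
- If $x>4^{-j}$, then $h(x,y)\ge x\ln(x/y)-x\ge2^jx$. In particular, $y^2\le4^{-j}h(x,y)$.

Integrating them against $m$, we obtain
$$\|(Q-\Gamma_j)P_j\|_2^2\le2\cdot4^{-j}\mathcal H_j,\qquad\operatorname{Tr}P_j\Gamma_j\le2^{-j}\mathcal H_j.\tag{2.10}$$
The operators $\Gamma_j$ increase with $j$. Therefore $t_j:=\operatorname{Tr}P_{\ge j}\Gamma_j$ satisfies
$$\sum_j2^jt_j\le\sum_j\sum_{i\ge j}2^{j-i}\mathcal H_i\le2\mathcal H.\tag{2.11}$$

Put $R_j=\frac12P_j+P_{>j}$. Then $P_+QP_+=Y+Y^*$, where
$$Y=\sum_jR_jQP_j=\sum_j(S_j+B_j),\qquad S_j=R_j(Q-\Gamma_j)P_j,\qquad B_j=R_j\Gamma_jP_j.$$
The series converges in $\|\cdot\|_2$, so by Fatou's lemma it suffices to bound $X$ on finite partial sums. Lemma 4(b) and (2.10) give $X(S_j)\le C\Lambda T2^{-j}\mathcal H$. The square roots are summable, and hence $X(\sum_jS_j)\le C\Lambda T\mathcal H$.

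Since $0\le\Gamma_j\le1$, we have
$$\|B_j\|\le1,\qquad\|B_j\|_2^2\le\|B_j\|_1\le\|R_j\Gamma_j^{1/2}\|_2\|\Gamma_j^{1/2}P_j\|_2\le t_j.$$
For $l\le j$ we split $B_l=P_{\le j}B_l+P_{>j}B_l$. Lemma 4(c) gives
$$|X(B_j,P_{\le j}B_l)|\le C\Lambda T\,2^{(j+l)/2}t_j.$$
For the other part, $\|P_{>j}B_l\|_2^2\le\operatorname{Tr}P_{>j}\Gamma_l\le t_j$. By the Cauchy–Schwarz inequality and Lemma 4(b),
$$|X(B_j,P_{>j}B_l)|\le C\big(\Lambda T2^jt_j\big)^{1/2}\big(\Lambda T2^lt_j\big)^{1/2}.$$
Summing over $l\le j$ and using (2.11), we find
$$X\Big(\sum_jB_j\Big)\le C\Lambda T\sum_j2^jt_j\le C\Lambda T\mathcal H.$$

*The hole–hole block.* We have $h(1-x,1-y)=h(x,y)$. The preceding argument therefore applies to $P_-QP_-$ with $\gamma,n,\epsilon$ replaced by $1-\gamma,1-n,-\epsilon$. All traces involved are finite, because they contain a projection onto a bounded set of momenta. ∎

We also need a version at zero temperature. Take $n=(1+e^{\epsilon/T})^{-1}$. Since $\operatorname{Tr}\epsilon(n-\gamma_0)\ge0$ and $S(n)\le CT$, Eq. (1.1) gives $T\mathcal H(\gamma,n)\le\mathcal T+CT^2$. Also $X(n-\gamma_0)\le CT$, because $\int|n-\gamma_0|\le CT$ and $v*|n-\gamma_0|\le C$. Lemma 5 thus implies, for every $0<T\le1$,
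$$X_<(\gamma-\gamma_0)\le C\Lambda(\mathcal T+T^2)+CT.\tag{2.12}$$

### 2.3 Step 3: Construction of the lower bounds

We apply Lemma 3 with a large number $A$ that depends only on $d$. The constants called $C_1$ in this step do not depend on $A$. At zero temperature we write $Q=\gamma-\gamma_0$. From (1.4) and $|x-\gamma_0(k)|\le1$ we get
$$\mathcal T\ge\operatorname{Tr}|\epsilon|Q^2\ge\sum_{|s|\ge1}\langle Q_s,D_sQ_s\rangle.\tag{2.13}$$

**The screened interaction.** Let $\kappa\ge C_A\delta^{1/2+1/\pi}$. Then $\Lambda\le3\ell_0$ for all $T$. Letting $T\to0$ in (2.12) gives $\frac g2X_<(Q)\le C_1\mathcal T/\ell_0$. By (2.9) and (2.13), $\frac g2X_>(Q)\le(1-A/\ell_0)\mathcal T$. For $A\ge C_1+1$, Eq. (1.4) yields
$$\mathcal E(\gamma)-\mathcal E(\gamma_0)\ge\mathcal T/\ell_0.$$
The right side vanishes only for $\gamma=\gamma_0$. This proves the first half of Theorem 3. For the rest of this step, $\kappa=0$.

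**States with at most $M$ waves.** Eq. (2.12) with $T=\delta^4$ gives
$$\tfrac g2X_<(Q)\le C_1\mathcal T/\ell_0+C\delta^4.$$
To use (2.8), we examine the set where $D_s<\sqrt\tau\varrho_s$. By (2.3), it is empty unless $|\nu|<100\tau$, and on it $\varrho_s<10\sqrt\tau$. On this set we therefore have
$$\sqrt\tau\varrho_s\le10\tau,\qquad|q|\le20\sqrt\tau,\qquad|p|\le2D_s\le20\tau.$$
Its measure is at most $C\tau^{(d+1)/2}$. Since $\|\hat Q_s(k)\|\le1$,
$$\big\langle Q_s,\max\{D_s,\sqrt\tau\varrho_s\}Q_s\big\rangle\le\langle Q_s,D_sQ_s\rangle+C\tau^{\frac{d+3}2}.$$
The last term is needed only if $Q_s\ne0$ and $|\nu|<100\tau$, and then $\{s,-s\}$ is a wave. Summing over $s$ and using (2.8), (2.13) and (1.4), we obtain
$$e_M\ge\mathcal E(\gamma_0)-CM\delta^{\frac{d+3}2}.\tag{2.14}$$

**Positive temperature.** Put $T_*=10\tau=10C_A\delta$, let $T\ge T_*$, and write $Q=\gamma-n_T$. We claim that
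$$\tfrac g2X(Q)\le(1-1/\ell_0)\,T\mathcal H(\gamma,n_T).\tag{2.15}$$
By (1.2) and Lemma 1, this makes $n_T$ the unique minimizer and proves Theorem 1(b).

Let $k_T$ be the Fermi radius from Lemma 7. If $T\ge1/\ell_0$, then
$$K\ge\max\{\tfrac12|k^2-k_T^2|,2T\}\ge c(1+k^2)/\ell_0,$$
and $K_s$ obeys the same lower bound. Since $g=C\ell_0^{-2}$, Eq. (2.15) follows from Kato's inequality and Lemma 1.

Now let $T_*\le T\le1/\ell_0$, so that $|k_T-1|\le C_1/\ell_0$. We dilate momenta to make the Fermi radius equal to $1$. In (2.15) this replaces $g$ and $T$ by
$$g'=g/k_T\le g(1+C_1/\ell_0),\qquad T'=T/k_T^2\ge5\tau.$$
The dilated reference state satisfies $\tilde\epsilon/\epsilon\ge1$. By (2.3),
$$K_s\ge\max\{D_s,10\tau\}\ge\max\{D_s,\sqrt\tau\varrho_s\}\qquad(|s|\ge1).$$
Lemmas 1 and 3 give $\frac g2X_>(Q)\le(1-A/\ell_0)T'\mathcal H$. Since $T'\ge\delta$, Lemma 5 gives $\frac g2X_<(Q)\le C_1T'\mathcal H/\ell_0$. Hence
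$$\tfrac{g'}2X(Q)\le\Big(1+\frac{C_1}{\ell_0}\Big)\Big(1-\frac{A-C_1}{\ell_0}\Big)T'\mathcal H.$$
This proves (2.15) if $A\ge2C_1+1$.

**The ground state energy.** The state $n_{T_*}$ has no waves, so (2.14) with $M=1$ applies to it. Its entropy is at most $CT_*$ by Lemma 7. For every state $\gamma$ we conclude that
$$\mathcal E(\gamma)\ge\mathcal F_{T_*}(\gamma)\ge\mathcal F_{T_*}(n_{T_*})\ge\mathcal E(\gamma_0)-C\delta^2.\tag{2.16}$$
Eqs. (2.14) and (2.16) are the upper bounds on the energy gain in Theorems 1(a) and 2.

### 2.4 Step 4: Trial states and end of the proof

**Lemma 6.** *There is a constant $C_0$ with the following property. Let $\ell_0\le\ell\le2\ell_0$, $a=\frac12e^{-\ell}$, $0<\sigma\le\infty$ and $\kappa\le ae^{-\sigma}$. Suppose that*
$$\frac g\pi\lambda(\ell,\sigma)\ge1+\frac{C_0}{\ell_0}.$$
*Then for every integer $1\le M\le ca^{1-d}$ there is a state $\gamma$ with $M$ waves and*
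$$\mathcal E(\gamma)\le\mathcal E(\gamma_0)-cMa^{d+3}.$$

*Proof.* Choose $M$ unit vectors with rational coordinates in an open hemisphere, at mutual distances larger than $4a$. This is possible because rational points are dense on the unit sphere.

Let $u$ be the top eigenfunction from Lemma 8, normalized by $\max u=1$. By concavity, $\|u\|_{L^2}^2\ge\ell/3$. For each chosen vector $e$, write $k=(p,q)$ with $p=k\cdot e$, and set
$$\Omega=\{2a^2\le|p|\le a,\ |q|\le a\},\qquad\psi(k)=\mathbb 1_\Omega(k)\,\frac{a^2}{|p|}\,u\Big(\ln\frac a{|p|}\Big).$$
Since $0\le\psi\le\frac12$, we can write $\psi=\sin\vartheta\cos\vartheta$ with $0\le\vartheta\le\pi/4$.

For $k\in\Omega$ the numbers $\epsilon(k\pm e)=\pm p+k^2/2$ have opposite signs. Exactly one of the two modes $(k+e,\uparrow)$ and $(k-e,\downarrow)$ is thus occupied in $\gamma_0$. We replace it by $\cos\vartheta$ times the occupied mode plus $\sin\vartheta$ times the empty one. Different vectors $e$ use disjoint sets of modes.

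The result is a projection $\gamma$ with $\operatorname{Tr}\gamma=\operatorname{Tr}\gamma_0$. It is periodic because the vectors $2e$ are rational, and its waves are the pairs $\pm2e$. Its components with $s\neq0$ are off-diagonal in spin, so its density is constant and $J(\gamma)=0$.

We evaluate (1.3). The radii $|k+e|$ and $|k-e|$ differ by at most $2|p|$. Since $\Sigma$ is radial, Lemma 4(a) with $T=|p|$ gives
$$|\Sigma(k+e)-\Sigma(k-e)|\le\|v*\Pi_{C|p|}\|_\infty\le C\ell_0|p|.$$
In $X(Q)$ we keep only the terms $s=\pm2e$. Using $\sin^2\vartheta\le\psi^2+4\psi^4$, we find
$$\mathcal E(\gamma)-\mathcal E(\gamma_0)\le\frac{2M}{(2\pi)^d}\Big[\Big(1+\frac C{\ell_0}\Big)\int|p|(\psi^2+4\psi^4)-\frac g2\int\psi\,(v*\psi)\Big].\tag{2.17}$$

Let $\mathcal B$ be the ball of radius $a$ in $\mathbb R^{d-1}$. The substitution $t=\ln(a/|p|)\in[0,\ell]$ gives
$$I:=\int|p|\psi^2=2a^4|\mathcal B|\,\|u\|^2_{L^2}\ge c\,\ell a^{d+3},\qquad\int|p|\psi^4\le a^4|\mathcal B|\le CI/\ell.$$
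Next, $|\mathcal B\cap(\mathcal B+q)|\ge|\mathcal B|(1-C|q|/a)$. In both dimensions the explicit form of $v$ then yields
$$\iint_{\mathcal B\times\mathcal B}v(k-k')\,dq\,dq'\ge|\mathcal B|\Big(\frac1\pi\ln\frac a{\sqrt{(p-p')^2+\kappa^2}}-C\Big)\ge|\mathcal B|\Big(\frac1\pi\min\{t,t',\sigma\}-C\Big).$$
There are four choices for the signs of $p$ and $p'$, and $(\int u)^2\le\ell\|u\|_{L^2}^2$. Therefore
$$\int\psi\,(v*\psi)\ge\Big(\frac2\pi\lambda(\ell,\sigma)-C\ell\Big)I.$$
The bracket in (2.17) is at most $\big(1+C/\ell_0-\frac g\pi\lambda(\ell,\sigma)\big)I$. For $C_0=C+1$ this is at most $-I/\ell_0\le-ca^{d+3}$. ∎

For $\kappa=0$ we take $\sigma=\infty$ and $\ell=\ell_0+C_0$. By (2.1) and Lemma 8, $\frac g\pi\lambda=(1+C_0/\ell_0)^2$, and $a$ is a constant multiple of $\sqrt\delta$. Each wave gains at least $c\,\delta^{(d+3)/2}$, and there is room for $c\,\delta^{(1-d)/2}$ waves. This completes the proofs of Theorems 1(a) and 2.

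For Theorem 3 we choose $\ell$ and $\sigma$ such that
$$\frac\sigma\ell=\frac\pi{4+\pi},\qquad\ell+\sigma=\Big(1+\frac2\pi\Big)(\ell_0+C_0).$$
Then $\ell=\frac{4+\pi}{2\pi}(\ell_0+C_0)$ lies in $[\ell_0,2\ell_0]$, and Lemma 8 again gives $\frac g\pi\lambda=(1+C_0/\ell_0)^2$. The number $ae^{-\sigma}$ is a constant multiple of $\delta^{1/2+1/\pi}$. Lemma 6 now proves the second half of Theorem 3.

Finally, let $\gamma$ be translation-invariant and $0\le T\le T_*$. By (2.14) with $M=1$ and by (2.16),
$$\mathcal F_T(\gamma)=\Big(1-\frac T{T_*}\Big)\mathcal E(\gamma)+\frac T{T_*}\mathcal F_{T_*}(\gamma)\ge\mathcal E(\gamma_0)-C\delta^{5/2}-CT\delta.$$
On the other hand, $f(T)\le f(0)\le\mathcal E(\gamma_0)-c\,\delta^2$. Taking $T/\delta$ small proves Theorem 1(c). ∎

## Appendix A. Properties of $n_T$ and $\lambda(\ell,\sigma)$

The existence of the fluid state is known, see [10]. We include the short argument, together with the bounds used above.

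**Lemma 7.** *Let $\kappa=0$ and $T>0$. There is a paramagnetic state $n_T=(1+e^{\tilde\epsilon/T})^{-1}$ with $\tilde\epsilon=k^2/2-g\,v*n_T-\mu$ for some $\mu\in\mathbb R$. There is also $k_T\in[0,2]$ such that*
$$\frac{\tilde\epsilon(k)}{k^2-k_T^2}\ge\frac12\qquad(|k|\neq k_T).$$
*If $T\le1$, then $|k_T-1|\le CT$ and $S(n_T)\le CT$.*

*Proof.* We minimize
$$\int\Big(\frac{k^2}2n+T\varphi(n)-\frac g2\,n\,(v*n)\Big)dk$$
over functions $0\le n\le1$ with $\int n=\int\gamma_0$. For such functions $v*n\le C$, and $\int(k^2n/4+T\varphi(n))$ is bounded below. The kinetic energy is therefore bounded along a minimizing sequence.

By the Riesz rearrangement inequality, we may take the sequence radial and non-increasing. It is then dominated by a multiple of $(1+|k|)^{-d-2}$. Helly's selection theorem, dominated convergence and Fatou's lemma produce a minimizer $n_T$. The exchange term is concave, so $n_T$ also minimizes the functional in which this term is linearized at $n_T$. The unique minimizer of that functional at the given density is the stated Fermi–Dirac function.

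The function $v*n_T$ is continuous, radial and non-increasing. Let $k_T$ be the radius at which $\tilde\epsilon$ vanishes, with $k_T=0$ if $\tilde\epsilon(0)\ge0$. Monotonicity of $\tilde\epsilon-k^2/2$ gives the bound on the quotient. Since $n_T\ge\frac12$ for $|k|<k_T$, we have $k_T^d\le2$.

Finally,
$$\big|n_T-\mathbb 1(|k|\le k_T)\big|+|\varphi(n_T)|\le Ce^{-|k^2-k_T^2|/4T}.$$
For $T\le1$ the integral of the right side is at most $CT$. This bounds the entropy and, by the density constraint, also $|k_T^d-1|$. ∎

**Lemma 8.** *We have $\lambda(\ell,\sigma)\le(2\ell/\pi)^2$, with equality if $\sigma\ge\ell$. Moreover,*
$$\lambda(\ell,\sigma)\le\Big(\frac{\ell+\sigma}{1+\pi/2}\Big)^2,$$
*with equality if $\sigma/\ell=\pi/(4+\pi)$. For $\sigma>0$ the top eigenfunction can be chosen non-negative, non-decreasing and concave.*

*Proof.* The norm vanishes at $\sigma=0$, increases with $\sigma$, and is constant for $\sigma\ge\ell$. We may thus assume $0<\sigma\le\ell$. Let $x\in(0,\pi/2]$ solve $\cot x=x(\ell-\sigma)/\sigma$, and put
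$$b=x/\sigma,\qquad u(t)=\sin\big(b\min\{t,\sigma\}\big).$$
For $t<\sigma$ one checks that $u'(t)=b^2\int_t^\ell u$. Hence $u$ is an eigenfunction with eigenvalue $b^{-2}$. Since $u$ and the kernel are positive, $\lambda=b^{-2}$.

For $\sigma=\ell$ we have $x=\pi/2$, which gives the first claim. In general,
$$b(\ell+\sigma)=2x+\cot x\ge1+\frac\pi2,$$
with equality at $x=\pi/4$. At that point $b\sigma=\pi/4$ and $b\ell=1+\pi/4$. ∎

## References

[1] A. W. Overhauser, *Giant spin density waves*, Phys. Rev. Lett. 4 (1960), 462; *Spin density waves in an electron gas*, Phys. Rev. 128 (1962), 1437.

[2] S. Zhang, D. M. Ceperley, *Hartree–Fock ground state of the three-dimensional electron gas*, Phys. Rev. Lett. 100 (2008), 236404.

[3] L. Baguet, F. Delyon, B. Bernu, M. Holzmann, *Hartree–Fock ground state phase diagram of jellium*, Phys. Rev. Lett. 111 (2013), 166402.

[4] B. Bernu, F. Delyon, M. Duneau, M. Holzmann, *Metal–insulator transition in the Hartree–Fock phase diagram of the fully polarized homogeneous electron gas in two dimensions*, Phys. Rev. B 78 (2008), 245110.

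[5] F. Delyon, B. Bernu, L. Baguet, M. Holzmann, *Upper bounds of spin-density wave energies in the homogeneous electron gas*, Phys. Rev. B 92 (2015), 235124.

[6] D. V. Deryagin, D. Yu. Grigoriev, V. A. Rubakov, *Standing wave ground state in high density, zero temperature QCD at large $N_c$*, Int. J. Mod. Phys. A 7 (1992), 659.

[7] E. Shuster, D. T. Son, *On finite-density QCD at large $N_c$*, Nucl. Phys. B 573 (2000), 434.

[8] T. Kojo, Y. Hidaka, K. Fukushima, L. McLerran, R. D. Pisarski, *Interweaving chiral spirals*, Nucl. Phys. A 875 (2012), 94.

[9] D. Gontier, C. Hainzl, M. Lewin, *Lower bound on the Hartree–Fock energy of the electron gas*, Phys. Rev. A 99 (2019), 052501.

[10] D. Gontier, M. Lewin, *Spin symmetry breaking in the translation-invariant Hartree–Fock electron gas*, SIAM J. Math. Anal. 51 (2019), 3388.

[11] A. Deuchert, *A lower bound for the BCS functional with boundary conditions at infinity*, J. Math. Phys. 58 (2017), 081901.

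[12] C. Hainzl, M. Lewin, R. Seiringer, *A nonlinear model for relativistic electrons at positive temperature*, Rev. Math. Phys. 20 (2008), 1283.

[13] R. L. Frank, C. Hainzl, R. Seiringer, J. P. Solovej, *Microscopic derivation of Ginzburg–Landau theory*, J. Amer. Math. Soc. 25 (2012), 667.

[14] I. Catto, C. Le Bris, P.-L. Lions, *On the thermodynamic limit for Hartree–Fock type models*, Ann. Inst. H. Poincaré Anal. Non Linéaire 18 (2001), 687.

[15] R. L. Frank, M. Lewin, E. H. Lieb, R. Seiringer, *A positive density analogue of the Lieb–Thirring inequality*, Duke Math. J. 162 (2013), 435.
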